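\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ci}{\mathbb C_\infty}
\newcommand{\Kbar}{\overline K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
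\DeclareMathOperator{\divisor}{div}

\title[Algebraic independence of Goss's zeta values]{An elementary proof of the algebraic independence of Goss's zeta values on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J93; Secondary 11G09, 11M38}
\keywords{Algebraic independence, Goss's zeta values, power sums, Mahler's method}

\begin{document}

\begin{abstract}
In 2020 Green and Ngo Dac found all algebraic relations among Anderson's and Goss's zeta values for the coordinate ring of an elliptic curve over $\Fq$, by computing Galois groups of $t$-motives. We give a short proof of their theorem which works directly with the truncations of the zeta series. It rests on the Riemann--Roch theorem, a congruence coming from a single Euler factor, and one auxiliary polynomial. It uses no motives, no log-algebraicity and no earlier transcendence result. The same proof applies to a curve of any genus with a rational point at infinity.
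\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\subsection{Background}
The zeta values introduced by Carlitz \cite{Car35} for $\Fq[\theta]$ were extended by Goss to the ring $A$ of functions on a curve over $\Fq$ with poles at a single place (see \cite[Chapter 8]{Gos96}). Goss asked which polynomial relations they satisfy. The answer is due to Chang and Yu \cite{CY07} for the projective line, and to Green and Ngo Dac \cite{GND20} for elliptic curves. Both proofs begin by realizing the zeta values as periods of $t$-motives.

We show that this step can be avoided. The partial sums of a zeta series form a sequence of algebraic numbers. We prove that these \emph{sequences} are algebraically independent, by reducing them modulo primes, and then we pass to their limits.

\subsection{Statement of Results}
Let $X/\Fq$ be a smooth, projective, geometrically connected curve of genus $g$, let $p$ be the characteristic, and fix $\infty\in X(\Fq)$. Write $K$ for the function field of $X$ and $A$ for the coordinate ring of $X\setminus\{\infty\}$. Let $K_\infty$ be the completion of $K$ at $\infty$, let $\Ci$ be a completed algebraic closure of $K_\infty$, and let $\Kbar$ be the algebraic closure of $K$ in $\Ci$. Fix a sign function $\sgn:K_\infty^\times\to\Fq^\times$. Goss's map $I\mapsto[I]$ is a homomorphism from the group of fractional ideals of $A$ to $\Ci^\times$ with $[xA]=x/\sgn(x)$ for $x\in K^\times$.

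Let $H\subset K_\infty$ be the Hilbert class field of $A$, let $h=[H:K]$, and let $\sigma_I\in G=\Gal(H/K)$ be the Artin symbol of $I$. Let $\rho$ be the standard sign-normalized Drinfeld module of rank one, so that its period lattice has the form $\pi_\rho A$. Write $\psi(I)\in H^\times$ for the constant coefficient of the monic isogeny $\rho_I$. For $n\geq1$, $\sigma\in G$ and $b\in H$, the partial zeta values and Anderson's zeta values \cite{And94} are
\[
\zeta_A(\sigma,n)=\sum_{\substack{I\subset A\\ \sigma_I=\sigma}}\frac1{[I]^n},
\qquad
\zeta_\rho(b,n)=\sum_{I\subset A}\frac{\sigma_I(b)}{\psi(I)^n}.
\]
Here and below, ideals are nonzero. If $O_L$ is the integral closure of $A$ in a finite extension $L$ of $K$, Goss's zeta value is $\zeta_{O_L}(n)=\sum_{\mathfrak I\subset O_L}[N_{L/K}\mathfrak I]^{-n}$. We put
\[
\cN=\{n\geq1:\ p\nmid n\ \text{ and }\ (q-1)\nmid n\}.
\]

\begin{theoremx}[Theorem \ref{thm:Anderson}]\label{thm:A}
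Let $b_1,\dots,b_h$ be a basis of $H$ over $K$. Then $\pi_\rho$ and the values $\zeta_\rho(b_i,n)$, for $1\leq i\leq h$ and $n\in\cN$, are algebraically independent over $\Kbar$.
\end{theoremx}

\begin{theoremx}[Corollary \ref{cor:Goss}]\label{thm:B}
Let $L$ be a field with $K\subset L\subset H$. Then $\pi_\rho$ and the values $\zeta_{O_L}(n)$, for $n\in\cN$, are algebraically independent over $\Kbar$.
\end{theoremx}

For $g=1$ these are the main theorem of Green and Ngo Dac and its application to Goss's problem \cite[Theorem 4.3 and Corollary 5.4]{GND20}. We allow any genus because the proof is no longer for it. We have not found the statements for general $g\geq2$ in the literature. The paper \cite{GND20} also contains a theorem on arbitrary logarithms of the tensor powers $\rho^{\otimes n}$, which we neither use nor reprove.

\subsection{Earlier proofs (the genus 0 case)}
Anderson and Thakur \cite{AT90} wrote the Carlitz zeta values as coordinates of logarithms on tensor powers of the Carlitz module. From this Yu obtained their transcendence and their linear relations \cite{Yu91,Yu97}. Chang and Yu \cite{CY07} obtained their algebraic relations by means of Papanikolas's Galois theory \cite{Pap08}, which depends on the criterion of Anderson, Brownawell and Papanikolas \cite{ABP04}.

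Denis \cite{Den06} and Pellarin \cite{Pel10} showed that results of this kind can also be reached by Mahler's method, without Galois groups. Fernandes \cite{Fer18} proved the analogue of Nishioka's theorem in positive characteristic. Recently Estienne \cite{Est26} used Mahler systems with algebraic coefficients to reprove Papanikolas's theorem on Carlitz logarithms. From this line of work we take the idea of treating the $q^d$th power of a uniformizer as a variable.

\subsection{Earlier proofs (the genus 1 case) and the present approach}
Partial results in positive genus were obtained by Lutes and Papanikolas \cite{LP13} and by Green \cite{Gre17}. The only proof of Theorem \ref{thm:A} for $g=1$ known to us is that of \cite{GND20}. It combines the explicit theory of $\rho^{\otimes n}$, an extension of the Anderson--Thakur theorem by Angl\`es, Ngo Dac and Tavares Ribeiro (see \cite[\S1.4]{GND20}), Yu's sub-$t$-module theorem \cite{Yu97}, Papanikolas's theorem \cite{Pap08}, and Hardouin's description of unipotent radicals \cite{Har11}.

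Our proof uses none of these. Apart from the Riemann--Roch theorem, its inputs are the classical facts listed in Section \ref{sec:notation}. It goes as follows.

\begin{itemize}
\item In Section \ref{sec:sequences} we show that the sum of $[I]^{-n}$ over the ideals of a given class and degree $d+g$ is the product of $\lambda(d)^n$, for one fixed sequence $\lambda$, and an algebraic function of the $q^d$th power of a uniformizer. Explicit formulas of this type appear in \cite{AT90} for $g=0$ and, in various cases of positive genus, in \cite{Tha92,GP18,Gre17}; see also \cite{And94,Fer22}. We need only the existence of such a formula, and this follows from Riemann--Roch.

\item In Section \ref{sec:truncated} we prove that the truncated zeta sums are algebraically independent as sequences. The reduction to a linear relation is the classical argument of Ostrowski and Kolchin \cite{Kol68}; see \cite{Sch08} for a version for sequences. Separating different $n$ by weights is an idea of \cite{CY07}. Our main observation is that the weights, and an action of $G$ on relations, both come from an elementary congruence (Lemma \ref{lem:weights}). Congruences of a different kind are used to prove algebraic independence of power series in \cite{ABD16}.

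\item In Section \ref{sec:Anderson} we pass to the limit by counting dimensions and applying Liouville's inequality. This step is modelled on the proof of Nishioka's theorem by Adamczewski and Faverjon \cite{AF22}, which builds on work of Mahler, Kubota, and Loxton and van der Poorten. It becomes very short here because the required nonvanishing is exactly the result of Section \ref{sec:truncated}.

\item In Section \ref{sec:Goss} we deduce Theorem \ref{thm:B} by a variant of the argument in \cite[\S5]{GND20}, which is credited there to Angl\`es.
\end{itemize}

\section{Background}

\subsection{Notation and classical facts}\label{sec:notation}
Let $v_\infty$ be the valuation of $\Ci$ with $v_\infty(K^\times)=\mathbb Z$, and put $\deg=-v_\infty$ and $|x|=q^{\deg x}$. An element of sign $1$ is called monic. Fix a monic uniformizer $u\in K$ at $\infty$, so that $H\subset K_\infty=\Fq((u))$.

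For each maximal ideal $\fp$ of $A$ we fix a place $\fP$ of $\Kbar$ above it. We write $x\equiv y\pmod\fP$ if $x$ and $y$ are $\fP$-integral and have the same residue. ``Almost all'' means all but finitely many. A nonzero element of $\Kbar$ is a $\fP$-unit for almost all $\fp$.

Since $[I]^h$ is the monic generator of $I^h$, we have $|[I]|=q^{\deg I}$ and $[\fp]\equiv0\pmod\fP$, and $[I]$ is a $\fP$-unit if $I$ is prime to $\fp$. All the $[I]$ lie in one finite extension of $K$.

\smallskip\noindent
\emph{Class field theory} (see \cite[Chapter 9]{Ros02}). The map $I\mapsto\sigma_I$ identifies the class group of $A$ with $G$. For $\fP$-integral $b\in H$ we have $b^{q^{\deg\fp}}\equiv\sigma_\fp(b)\pmod\fP$. Each $\sigma\in G$ equals $\sigma_\fp$ for infinitely many $\fp$.

\smallskip\noindent
\emph{The module $\rho$} (see \cite[Chapters 4 and 7]{Gos96}). The power series
\[
\exp_\rho(x)=x\prod_{0\neq a\in A}\Bigl(1-\frac{x}{\pi_\rho a}\Bigr)
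\]
has coefficients in $H$. The map $\psi$ extends to fractional ideals, and $\psi(xI)=x\psi(I)$ for monic $x\in K^\times$.

\smallskip\noindent
\emph{The shtuka function} (see \cite{Tha93}). For $a\in K$ we write $\tilde a$ for $a$ regarded as a function on $X$ rather than as a scalar. Let $\Xi\in X(K)$ be the point with $\tilde a(\Xi)=a$ for all $a$. For a function, point or divisor on $X_H$, a superscript $(j)$ means that the scalars are raised to the power $q^j$. Thus $\tilde a(\Xi^{(j)})=a^{q^j}$. The points $\Xi^{(j)}$ are distinct and avoid the support of every divisor defined over $\Fq$. For a divisor $D$, we write $\cL(D)$ for its Riemann--Roch space, taken over $\Kbar$ unless stated otherwise.

There are a divisor $V$ on $X_H$ and a function $f\in H(X)$ such that
\begin{equation}\label{eq:shtuka}
\divisor(f)=V^{(1)}-V+(\Xi)-(\infty),\qquad (\tilde uf)(\infty)=1.
\end{equation}
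We recall the reason. Lang's isogeny $1-\mathrm{Frob}$ of the Jacobian is an abelian \'etale covering which splits over the origin. Its pullback to $X$ along $P\mapsto(P)-(\infty)$ is therefore abelian, unramified and split at $\infty$, so it has an $H$-point above $\Xi$. As $X$ has a rational point, this $H$-point of the Jacobian is the class of a divisor $V$ on $X_H$. Finally $V$ and $V^{(1)}$ have the same multiplicity at $\infty$, so $f$ has a simple pole there and can be normalized.

\subsection{Germs of sequences}\label{sec:germs}
A \emph{germ} is a sequence $x=(x(d))_d$ in $\Ci$, defined for all large integers $d$. Two germs are identified if they agree for all large $d$. Germs form a $\Ci$-algebra under termwise operations. The shift $(\phi x)(d)=x(d+1)$ is an automorphism of this algebra, and only the constant germs are fixed by it. For $b\in H$ we put
\[
b^*=(b^{q^d})_d,\qquad\text{and we set}\quad z=u^*.
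\]

Let $\cM$ be the field of Laurent series $y=\sum_{j\geq j_0}y_jz^j$ which converge in a punctured neighbourhood of $0$ and whose coefficients lie in a finite extension of $K$ (depending on $y$). Such a series defines a germ, with terms $y(d)=\sum_jy_ju^{jq^d}$. If $y\neq0$ and $\ord y$ is its order in $z$, then
\begin{equation}\label{eq:ord}
v_\infty(y(d))=q^d\ord y+\text{constant}\qquad\text{for large }d.
\end{equation}
So we may regard $\cM$ as a field of germs. The shift acts on it by $z\mapsto z^q$, and hence $\ord\phi y=q\ord y$.

For $b\in H$, the germ $b^*$ is the element of $\Fq((z))\subset\cM$ obtained by replacing $u$ by $z$ in the expansion of $b$. We define
\[
F=\Kbar(b^*:b\in H)\subset\cM.
\]
This field contains $\Kbar(z)$, it is stable under $\phi$, and its elements have their terms in $\Kbar$. Comparing coefficients shows that $\Kbar$ and $\Fq((z))$ are linearly disjoint over $\Fq$. Thus $F$ is the fraction field of $\Kbar\otimes_{\Fq}H$, and each $\sigma\in G$ defines a $\Kbar$-automorphism $y\mapsto y^\sigma$ of $F$ with $(b^*)^\sigma=\sigma(b)^*$.

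\section{Constructing sequences connected to zeta values}\label{sec:sequences}

For $\sigma\in G$ and $n\geq1$ we consider the germs
\[
S_{\sigma,n}(d)=\sum_{\substack{I\subset A,\ \sigma_I=\sigma\\ \deg I=d+g}}\frac1{[I]^n},
\qquad
Z_{\sigma,n}(d)=\sum_{\substack{I\subset A,\ \sigma_I=\sigma\\ \deg I<d+g}}\frac1{[I]^n},
\qquad
\lambda=S_{\id,1}.
\]
Then $\phi Z_{\sigma,n}=Z_{\sigma,n}+S_{\sigma,n}$, and $Z_{\sigma,n}(d)$ tends to $\zeta_A(\sigma,n)$. Since $A$ is the only integral ideal of degree $0$, for $d\geq1$ we have
\begin{equation}\label{eq:size}
|Z_{\id,n}(d)|=1,\qquad |Z_{\sigma,n}(d)|<1\quad(\sigma\neq\id).
\end{equation}

\subsection{Power sums}
The following lemma produces elements of $F$.

\begin{lemma}\label{lem:RR}
Let $D_1,D_2$ be divisors on $X_H$ with $\deg D_1+\deg D_2=g$. For large $d$ one can choose nonzero functions $\eta_d\in\cL(D_1+D_2^{(d)})$ with the following property. If $P\in X(H)$ and $t\in H(X)^\times$ are such that $t\eta_d$ is regular at $P$ for large $d$, then the germ $((t\eta_d)(P))_d$ belongs to $F$.
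\end{lemma}

\begin{proof}
The field $H$ embeds in $F$ in two ways: as constants, and by $b\mapsto b^*$. We pull objects back from $X_H$ to $X_F$ along the first embedding, unless they carry a star, in which case we use the second. By Riemann--Roch there is a nonzero function $\eta$ on $X_F$ with $\divisor(\eta)+D_1+D_2^*\geq0$. Write $\eta$ as a quotient of two sums $\sum_ky_k\tilde a_k$ with $y_k\in F$ and $a_k\in A$, and define $\eta_d$ by replacing each $y_k$ by $y_k(d)$.

A nonzero element of $F$ is an invertible germ. So any finite set of polynomial equations and inequations among elements of $F$ holds termwise for large $d$. In particular $\eta_d$ is defined and nonzero. If $t_1,t_2$ are equations for $D_1,D_2$ on affine open sets $U_1,U_2\subset X_H$, then the regularity of $\eta t_1t_2^*$ on $U_1\cap U_2^*$ is expressed by finitely many equations. Hence $\eta_dt_1t_2^{(d)}$ is regular on $U_1\cap U_2^{(d)}$ for large $d$. Letting $U_1$ and $U_2$ run through finite covers, we get $\eta_d\in\cL(D_1+D_2^{(d)})$.

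Finally, expand the numerator and denominator of $t\eta$ in a local parameter at $P$ defined over $H$. The coefficients specialize termwise. So for large $d$ the function $t\eta_d$ has the same order at $P$ as $t\eta$, and its leading coefficient is the $d$th term of that of $t\eta$.
\end{proof}

\begin{proposition}\label{prop:sums}
Let $\sigma\in G$ and $n\geq1$.
\begin{enumerate}
\item The germ $S_{\sigma,1}$ is invertible, and $S_{\sigma,n}\in F\lambda^n$.
\item We have $\phi\lambda/\lambda\in F^\times$ and $\ord(\phi\lambda/\lambda)=q$.
\item We have $Z_{\id,q-1}\in F^\times\lambda^{q-1}$ and $\zeta_A(\id,q-1)\in\Kbar^\times\pi_\rho^{q-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Throughout, $d$ is large.

\smallskip\noindent
\emph{Step 1: Carlitz's generating function.}
Choose a fractional ideal $J$ with $\sigma_J=\sigma^{-1}$, taking $J=A$ if $\sigma=\id$. Let $a_0,a_1,\dots$ be an $\Fq$-basis of $J$ consisting of monic elements of strictly increasing degrees, and let $W_d$ be the span of $a_0,\dots,a_{d-1}$. By Riemann--Roch, $a_d$ has degree $N_d=d+g+\deg J$. So the ideals occurring in $S_{\sigma,n}(d)$ are the $aJ^{-1}$ with $a\in a_d+W_d$. The polynomial
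\[
E_d(x)=\prod_{w\in W_d}\frac{x-w}{a_d-w}=\sum_{i=0}^dc_i(d)x^{q^i}
\]
is $\Fq$-linear, with $c_0(d)\neq0$. The roots of $1-E_d(x)$ are simple and are the elements of $a_d+W_d$. Taking the logarithmic derivative gives
\[
\frac{c_0(d)}{1-E_d(x)}=\sum_{a\in a_d+W_d}\frac1{a-x}=\sum_{n\geq1}[J]^{-n}S_{\sigma,n}(d)\,x^{n-1}.
\]
Hence $S_{\sigma,1}=[J]c_0$ is invertible, and $S_{\sigma,n}$ is a $\Kbar$-linear combination of products $c_{i_1}\cdots c_{i_r}$ with $q^{i_1}+\dots+q^{i_r}=n$.

\smallskip\noindent
\emph{Step 2: the germs $c_i$.}
Write $f$ as a quotient of two sums $\sum_kb_k\tilde x_k$ with $b_k\in H$ and $x_k\in A$. The corresponding elements $\sum_kb_k^*x_k$ of $F$ are nonzero by linear disjointness, and their quotient is the germ $(f^{(d)}(\Xi))_d$. So we can fix $s\geq0$ such that $f^{(j)}$ is regular and nonzero at $\Xi$ for all $j>s$. Put
\[
\Pi_d=f^{(s+1)}\cdots f^{(d)},\qquad \ell(d)=\Pi_d(\Xi).
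\]
Then $\ell$ is invertible and $\phi\ell/\ell\in F^\times$. We claim that for each fixed $i\geq0$,
\begin{equation}\label{eq:claim}
c_i\,\ell^{q^i}\in F.
\end{equation}

Regard $J$ as a divisor on $X$. The space $\cL(N_d(\infty)-J)$ has basis $\tilde a_0,\dots,\tilde a_d$, and every $\beta$ in it satisfies
\begin{equation}\label{eq:Lagrange}
\sum_{j=0}^dc_j(d)\,\beta(\Xi^{(j)})=(\tilde u^{N_d}\beta)(\infty).
\end{equation}
Indeed, for $\beta=\tilde a_k$ the left side is $E_d(a_k)$, so both sides are $1$ if $k=d$ and $0$ if $k<d$. Moreover, a nonzero $\beta$ cannot vanish at all of $\Xi,\dots,\Xi^{(d)}$, because the Moore determinant $\det(a_k^{q^j})_{0\leq j,k\leq d}$ is nonzero.

To isolate $c_i(d)$ in \eqref{eq:Lagrange} we take $\beta$ in $\cL(\Delta_d)$, where
\[
\Delta_d=N_d(\infty)-J-\sum_{0\leq j\leq d,\ j\neq i}(\Xi^{(j)}).
\]
This divisor has degree $g$. By \eqref{eq:shtuka},
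\[
\divisor(\Pi_d^{(i)})=V^{(d+i+1)}-V^{(s+i+1)}+\sum_{j=s+i+1}^{d+i}(\Xi^{(j)})-(d-s)(\infty).
\]
Put $e=s+g+\deg J$. Then $\Delta_d+\divisor(\Pi_d^{(i)})=D_1+D_2^{(d)}$, where
\[
D_1=e(\infty)-J-V^{(s+i+1)}-\sum_{\substack{0\leq j\leq s+i\\ j\neq i}}(\Xi^{(j)}),
\qquad
D_2=V^{(i+1)}+\sum_{j=1}^i(\Xi^{(j)})
\]
do not depend on $d$. Let $\eta_d$ be given by Lemma \ref{lem:RR}. Then $\beta=\eta_d\Pi_d^{(i)}$ is a nonzero element of $\cL(\Delta_d)$, and so $\beta(\Xi^{(i)})\neq0$. We have
\[
\Pi_d^{(i)}(\Xi^{(i)})=\ell(d)^{q^i},\qquad(\tilde u^{d-s}\Pi_d^{(i)})(\infty)=1.
\]
It follows that $\eta_d$ is regular and nonzero at $\Xi^{(i)}$, that $\tilde u^e\eta_d$ is regular at $\infty$, and that \eqref{eq:Lagrange} reads
\[
c_i(d)\,\ell(d)^{q^i}\,\eta_d(\Xi^{(i)})=(\tilde u^e\eta_d)(\infty).
\]
By Lemma \ref{lem:RR}, this proves \eqref{eq:claim}.

\smallskip\noindent
\emph{Step 3: conclusion.}
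Steps 1 and 2 give $S_{\sigma,n}\in F\ell^{-n}$, and in particular $\lambda\in F^\times\ell^{-1}$. This proves (1) and the first half of (2).

Now let $J=A$, so that $\lambda=c_0$. The product defining $E_d$ shows that
\[
v_\infty(\lambda(d))=q^d(d+g)-\sum_{0\neq w\in W_d}\deg w.
\]
The $q^{d+1}-q^d$ elements of $W_{d+1}\setminus W_d$ have degree $d+g$. Hence $v_\infty(\lambda(d+1))-v_\infty(\lambda(d))=q^{d+1}$, and (2) follows from \eqref{eq:ord}.

Comparing the coefficients of $x^{q-1}$ in $c_0(d)x/E_d(x)=\sum_{w\in W_d}x/(x-w)$, we get
\[
\frac{c_1(d)}{c_0(d)}=\sum_{0\neq w\in W_d}w^{1-q}=-Z_{\id,q-1}(d).
\]
So $Z_{\id,q-1}\in F\lambda^{q-1}$ by \eqref{eq:claim}. As $d\to\infty$, the polynomial $E_d(x)/c_0(d)$ tends coefficientwise to $\pi_\rho^{-1}\exp_\rho(\pi_\rho x)$, in which the coefficient of $x^q$ lies in $H\pi_\rho^{q-1}$. Thus $\zeta_A(\id,q-1)\in H\pi_\rho^{q-1}$. Both the germ and its limit are nonzero by \eqref{eq:size}. This proves (3).
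\end{proof}

\begin{corollary}\label{cor:parity}
If $x\in F^\times\lambda^w$ and $(q-1)\nmid w$, then $\phi x/x$ is an element of $F^\times$ of nonzero order. In particular, $|x(d)|$ tends to $0$ or to $\infty$.
\end{corollary}

\begin{proof}
If $x=y\lambda^w$, then $\ord(\phi x/x)=(q-1)\ord y+qw\equiv w\pmod{q-1}$. Now apply \eqref{eq:ord}.
\end{proof}

\subsection{Limits and heights}

\begin{lemma}\label{lem:tails}
There are $y_0\in\cM^\times$ and $y_{\sigma,n}\in\cM$, for $\sigma\in G$ and $n\in\cN$, such that the following identities of germs hold:
\[
\pi_\rho^{q-1}=y_0\lambda^{q-1},\qquad \zeta_A(\sigma,n)=Z_{\sigma,n}+y_{\sigma,n}\lambda^n.
\]
\end{lemma}

\begin{proof}
Let $r\in\cM$ have positive order. On a small disc about $0$, the series $\phi^jr$ have supremum norm less than $1$ and tend uniformly to $0$. Hence
\[
\Sigma(r)=\sum_{j\geq0}\,\prod_{i=0}^{j-1}\phi^ir\qquad\text{and}\qquad\Omega(r)=\prod_{j\geq0}(1+\phi^jr)
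\]
converge both $z$-adically and uniformly on this disc. So they belong to $\cM$, and they can be evaluated termwise.

Let $Z=Z_{\id,q-1}$ and $r=\phi Z/Z-1$. By Proposition \ref{prop:sums} we have $r\in F$. Since $r(d)\to0$, its order is positive. Then $\zeta_A(\id,q-1)=Z\,\Omega(r)$, and Proposition \ref{prop:sums}(3) gives the first identity.

Let $S=S_{\sigma,n}\in F\lambda^n$. If $S=0$, take $y_{\sigma,n}=0$. Otherwise $r=\phi S/S$ has nonzero order by Corollary \ref{cor:parity}, and this order is positive because $S(d)\to0$. Then $\zeta_A(\sigma,n)-Z_{\sigma,n}=S\,\Sigma(r)\in\cM\lambda^n$.
\end{proof}

For $\xi$ in a fixed finite extension $k\subset\Kbar$ of $K$, let $\hgt(\xi)$ be the degree over $\Fq$ of the polar divisor of $\xi$. Enlarging $k$ multiplies all heights by a constant. A nonzero function has as many zeros as poles, which gives Liouville's inequality
\begin{equation}\label{eq:Liouville}
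v_\infty(\xi)\leq\hgt(\xi)\qquad(\xi\in k^\times).
\end{equation}

\begin{lemma}\label{lem:heights}
Let $k$ contain all the $[I]$. For fixed $\sigma$ and $n$, the heights of $\lambda(d)$ and $Z_{\sigma,n}(d)$ are $O(q^d)$.
\end{lemma}

\begin{proof}
Let $M_d$ be the least common multiple of the ideals of $A$ of degree at most $d+g$. For each of these ideals $I$, the polar divisor of $[I]^{-n}$ is at most $n$ times the pullback of $M_d$ to $k$. The same bound then holds for any sum of these elements. Finally,
\[
\deg M_d=\sum_\fp\Bigl\lfloor\frac{d+g}{\deg\fp}\Bigr\rfloor\deg\fp\leq\sum_{j=1}^{d+g}\#X(\mathbb F_{q^j})=O(q^d),
\]
since a finite map $X\to\mathbb P^1$ shows that $\#X(\mathbb F_{q^j})=O(q^j)$.
\end{proof}

\section{Algebraic relations among truncated zeta values}\label{sec:truncated}

\subsection{Weights}
All germs in this section have their terms in $\Kbar$.

\begin{definition}
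A germ $x$ \emph{has weight} $w\in\mathbb Z$ if there are germs $x^\sigma$ ($\sigma\in G$), with $x^{\id}=x$, such that for each large $d$,
\[
[\fp]^w\,x(d+\deg\fp)\equiv x^{\sigma_\fp}(d)\pmod\fP\qquad\text{for almost all }\fp.
\]
The exceptional primes may depend on $d$.
\end{definition}

Each class contains infinitely many primes, so $x$ and $w$ determine the germs $x^\sigma$. The germs of a given weight are closed under addition, weights add under multiplication, and $x\mapsto x^\sigma$ respects both operations. If all the $x^\sigma$ are invertible, then $x^{-1}$ has weight $-w$ and $(x^{-1})^\sigma=(x^\sigma)^{-1}$. Indeed, for each large $d$ the numbers $x^\sigma(d)$ are then $\fP$-units for almost all $\fp$.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item Every $y\in F$ has weight $0$, with $y^\sigma$ as in Section \ref{sec:germs}.
\item The germs $Z_{\gamma,n}$ and $S_{\gamma,n}$ have weight $n$, with $Z_{\gamma,n}^\sigma=Z_{\gamma\sigma^{-1},n}$ and $S_{\gamma,n}^\sigma=S_{\gamma\sigma^{-1},n}$.
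\item If a finite sum of germs of distinct weights is zero, then every summand is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear for constants. For $y=b^*$ it is the $q^d$th power of the congruence $b^{q^{\deg\fp}}\equiv\sigma_\fp(b)$. The general case follows by taking sums, products and quotients.

(2) In the sum $Z_{\gamma,n}(d+\deg\fp)$, the ideals divisible by $\fp$ contribute exactly $[\fp]^{-n}Z_{\gamma\sigma_\fp^{-1},n}(d)$. The other terms are $\fP$-integral, so they vanish modulo $\fP$ after multiplication by $[\fp]^n$. The same argument applies to $S_{\gamma,n}$.

(3) Let $x$ be the summand of largest weight $w$, and let $d$ be large. Evaluate the sum at $d+\deg\fp$ and multiply by $[\fp]^w$. This gives $x(d)\equiv0\pmod\fP$ for almost all principal $\fp$, so $x(d)=0$. Conclude by induction on the number of summands.
\end{proof}

\subsection{Independence of the sequences}

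\begin{proposition}\label{prop:germs}
The germs $\lambda$ and $Z_{\gamma,n}$, for $\gamma\in G$ and $n\in\cN$, are algebraically independent over $F$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:sums}(1) and Lemma \ref{lem:weights}, the elements of $F\lambda^w$ have weight $w$ for every $w\in\mathbb Z$. So the sum $\Lambda=\sum_{w\in\mathbb Z}F\lambda^w$ is direct, that is, $\lambda$ is transcendental over $F$. By Proposition \ref{prop:sums}, the ring $\Lambda$ is stable under $\phi$ and contains every $S_{\gamma,n}$.

Let $Z$ and $S$ be the families $(Z_{\gamma,n})$ and $(S_{\gamma,n})$, where $\gamma$ runs over $G$ and $n$ over a finite subset of $\cN$. Let $Y=(Y_{\gamma,n})$ be indeterminates, and give $Y_{\gamma,n}$ the weight $n$. Call $P\in\Lambda[Y]$ a \emph{relation} if $P(Z)=0$. We must show that every relation is zero.

Suppose not. Order the monomials in $Y$ by total degree and then lexicographically, and choose a nonzero relation $P$ with least leading monomial. By Lemma \ref{lem:weights}(3), the components of $P$ of each weight are again relations. So we may assume that $P$ is homogeneous for the weight. Its leading coefficient is then a unit of $\Lambda$, and we divide by it. Now $P$ is nonconstant, has leading coefficient $1$, and is homogeneous of some weight $w\geq1$. Put
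\[
Q(Y)=P(Y+Z),\qquad\text{so that }Q(0)=0.
\]

\smallskip\noindent
\emph{Step 1: $Q$ has constant coefficients.}
Let $\phi$ act on polynomials through their coefficients. Since $\phi Z=Z+S$, the polynomial $(\phi P)(Y+S)$ is a relation. It has the same leading term as $P$, so it equals $P$ by minimality. Therefore
\[
(\phi Q)(Y)=(\phi P)(Y+Z+S)=P(Y+Z)=Q(Y),
\]
and so $Q\in\Kbar[Y]$. As $Q$ is homogeneous of weight $w$ and constants have weight $0$, every monomial occurring in $Q$ has weight $w$.

\smallskip\noindent
\emph{Step 2: $Q$ is additive.}
Take new indeterminates $T$ and write $Q(T-Y)=\sum_\alpha Q_\alpha(Y)T^\alpha$. The $Q_\alpha(Z)$ are the coefficients of $Q(T-Z)=P(T)$, so they lie in $\Lambda$. For $\alpha\neq0$, the relation $Q_\alpha(Y)-Q_\alpha(Z)$ has smaller total degree than $P$. It is therefore zero, and $Q_\alpha$ is constant. Hence $Q(T-Y)-Q(-Y)$ does not depend on $Y$, and setting $Y=0$ shows that it equals $Q(T)$.

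An additive polynomial is a linear combination of monomials $Y_{\gamma,n}^{p^j}$. Here all of them have weight $np^j=w$. Since $p\nmid n$, this equation determines $n$ and $j$. Thus $Q=(\sum_\gamma e_\gamma Y_{\gamma,n})^{p^j}$ for a single $n\in\cN$ and some $e_\gamma\in\Kbar$, not all zero. As $Q(Z)=-Q(-Z)=-P(0)$, we obtain
\begin{equation}\label{eq:linear}
\Bigl(\sum_{\gamma\in G}e_\gamma Z_{\gamma,n}\Bigr)^{p^j}=y\lambda^w\qquad\text{for some }y\in F.
\end{equation}

\smallskip\noindent
\emph{Step 3: a contradiction.}
Choose $\sigma$ with $|e_\sigma|$ maximal, and apply $x\mapsto x^\sigma$ to \eqref{eq:linear}. By Lemma \ref{lem:weights} and Proposition \ref{prop:sums}(1),
\[
\Bigl(\sum_{\gamma\in G}e_\gamma Z_{\gamma\sigma^{-1},n}\Bigr)^{p^j}=y^\sigma\,(S_{\sigma^{-1},1})^w\in F\lambda^w.
\]
By \eqref{eq:size}, the terms of this germ all have absolute value $|e_\sigma|^{p^j}\neq0$. Since $q-1$ does not divide $w=np^j$, this contradicts Corollary \ref{cor:parity}.
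\end{proof}

\section{Algebraic relations among Anderson's zeta values}\label{sec:Anderson}

\subsection{An auxiliary polynomial}
The next lemma contains all the transcendence theory that we need.

\begin{lemma}\label{lem:aux}
Let $x=(x_1,\dots,x_m)$ be germs with terms in a finite extension $k$ of $K$, such that $|x_i(d)|=O(1)$ and $\hgt(x_i(d))=O(q^d)$. If $x_1,\dots,x_m$ are algebraically independent over $\Kbar(z)$, then they are algebraically independent over $\cM$.
\end{lemma}

\begin{proof}
Suppose that $\Phi(x)=0$, where $\Phi\in\cM[Y_1,\dots,Y_m]$ is nonzero of total degree $\delta$. After enlarging $k$ and multiplying by a power of $z$, we may assume that the coefficients of $\Phi$ lie in $k[[z]]$ and are not all divisible by $z$. Since $\hgt(z(d))=q^d\hgt(u)$, we can fix an integer $c$ such that
\[
\hgt(z(d))+\sum_{i=1}^m\hgt(x_i(d))\leq(c-1)q^d\qquad\text{for large }d.
\]

Let $D\geq\delta$ be an integer, and consider polynomials in $Y$ over $k[z]/(z^{cD})$. Multiplication by $\Phi$ is injective on them, as one sees from the terms of lowest order in $z$. It maps the polynomials of degree at most $D-\delta$ into those of degree at most $D$, with a cokernel of $k$-dimension
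\[
cD\left(\binom{D+m}{m}-\binom{D-\delta+m}{m}\right)=O(D^m).
\]
On the other hand, the elements of $k[z,Y]$ of total degree at most $D$ form a space of dimension $\binom{D+m+1}{m+1}>D^{m+1}/(m+1)!$. So we can fix $D$ and a nonzero $R\in k[z,Y]$ of total degree at most $D$ whose image in the cokernel is zero. This means that
\[
R=\Phi\Psi+z^{cD}\Theta,
\]
where $\Psi\in k[z,Y]$ and $\Theta$ is a polynomial in $Y$ whose coefficients are convergent power series in $z$.

Put $\xi_d=R(z(d),x(d))\in k$. Since $\Phi(x)=0$ and the $x_i(d)$ are bounded, we have $v_\infty(\xi_d)\geq cDq^d-O(1)$. Since $R$ has degree at most $D$, we have $\hgt(\xi_d)\leq(c-1)Dq^d+O(1)$. By \eqref{eq:Liouville}, $\xi_d=0$ for all large $d$. Thus $R(z,x)=0$, contrary to the hypothesis.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:partial}
The period $\pi_\rho$ and the values $\zeta_A(\sigma,n)$, for $\sigma\in G$ and $n\in\cN$, are algebraically independent over $\Kbar$.
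\end{theorem}

\begin{proof}
The germs $\lambda$ and $Z_{\sigma,n}$ are bounded and have heights $O(q^d)$ by Lemma \ref{lem:heights}. They are algebraically independent over $\Kbar(z)$ by Proposition \ref{prop:germs}. By Lemma \ref{lem:aux}, they generate a polynomial ring over $\cM$. With the notation of Lemma \ref{lem:tails}, the germs $\lambda$ and $Z_{\sigma,n}+y_{\sigma,n}\lambda^n$ form another system of variables for this ring. Hence
\[
\pi_\rho^{q-1}=y_0\lambda^{q-1}\qquad\text{and the}\qquad\zeta_A(\sigma,n)=Z_{\sigma,n}+y_{\sigma,n}\lambda^n
\]
are algebraically independent over $\cM$, and in particular over $\Kbar$. Replacing $\pi_\rho^{q-1}$ by $\pi_\rho$ does not affect this.
\end{proof}

\begin{theorem}\label{thm:Anderson}
Let $b_1,\dots,b_h$ be a basis of $H$ over $K$. Then $\pi_\rho$ and the values $\zeta_\rho(b_i,n)$, for $1\leq i\leq h$ and $n\in\cN$, are algebraically independent over $\Kbar$.
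\end{theorem}

\begin{proof}
The quotient $[I]/\psi(I)\in\Kbar^\times$ is unchanged when $I$ is multiplied by a principal ideal. Denote it by $\kappa_\sigma$, where $\sigma=\sigma_I$. Then
\[
\zeta_\rho(b_i,n)=\sum_{\sigma\in G}\sigma(b_i)\,\kappa_\sigma^n\,\zeta_A(\sigma,n).
\]
The matrix $(\sigma(b_i))_{i,\sigma}$ is invertible because $H/K$ is Galois. So for each $n$ this is an invertible $\Kbar$-linear change of variables, and Theorem \ref{thm:partial} applies.
\end{proof}

\begin{remark}
The values at $n\notin\cN$ are governed by known identities. We have $\zeta_A(\sigma,pn)=\zeta_A(\sigma,n)^p$, and Goss showed that $\zeta_A(\sigma,n)\in\Kbar\pi_\rho^n$ when $q-1$ divides $n$ (see \cite[\S\S8.18--8.22]{Gos96}). By Theorem \ref{thm:partial}, these identities generate all algebraic relations among $\pi_\rho$ and the partial zeta values at positive integers.
\end{remark}

\section{Algebraic relations among Goss's zeta values}\label{sec:Goss}

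For $\chi\in\widehat G=\Hom(G,\overline{\mathbb F}_q^\times)$, let $L(n,\chi)=\sum_{I\subset A}\chi(\sigma_I)[I]^{-n}$.

\begin{theorem}
The period $\pi_\rho$ and the values $L(n,\chi)$, for $\chi\in\widehat G$ and $n\in\cN$, are algebraically independent over $\Kbar$.
\end{theorem}

\begin{proof}
We have $L(n,\chi)=\sum_\sigma\chi(\sigma)\zeta_A(\sigma,n)$, and distinct characters are linearly independent. Apply Theorem \ref{thm:partial}.
\end{proof}

\begin{corollary}\label{cor:Goss}
Let $L$ be a field with $K\subset L\subset H$. Then $\pi_\rho$ and the values $\zeta_{O_L}(n)$, for $n\in\cN$, are algebraically independent over $\Kbar$.
\end{corollary}

\begin{proof}
In the group algebra $\Ci[\Gal(L/K)]$ we have the Euler product
\[
\sum_{\sigma\in G}\zeta_A(\sigma,n)\,\sigma|_L=\prod_\fp\bigl(1-[\fp]^{-n}\sigma_\fp|_L\bigr)^{-1}.
\]
Take determinants in the regular representation. If $\sigma_\fp|_L$ has order $r$, the factor at $\fp$ gives $(1-[\fp]^{-nr})^{-[L:K]/r}$. This is the product of the Euler factors of $\zeta_{O_L}(n)$ at the primes above $\fp$. Hence $\zeta_{O_L}(n)$ is a polynomial over $\mathbb F_p$ in the $\zeta_A(\sigma,n)$, $\sigma\in G$. This polynomial is nonconstant, since $\zeta_A(\id,n)^{[L:K]}$ occurs in it with coefficient $1$. Nonconstant polynomials in disjoint sets of variables are algebraically independent, so Theorem \ref{thm:partial} gives the result.
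\end{proof}

\end{document}
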